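# Factorization Algebras for Elliptic Bulk-Boundary Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rabinovich constructed factorization algebras of quantum observables on manifolds with boundary, for theories which are topological normal to the boundary and which can be doubled across it together with a gauge fixing. We remove these hypotheses. We carry out the renormalization, the obstruction theory and the construction of observables for every Batalin–Vilkovisky theory with an elliptic Lagrangian differential boundary condition. As an application, we quantize Chern–Simons theory with the chiral WZW boundary condition on every compact oriented three-manifold.

## 1. Introduction

The Batalin–Vilkovisky (BV) formalism of Costello and Gwilliam [Cos11, CG17, CG21] organizes perturbative quantum field theory around three theorems. A classical theory can be renormalized. The failure of the result to be gauge invariant is measured in the cohomology of local functionals. When this failure can be removed, the observables form a factorization algebra on spacetime.

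Rabinovich [Rab21] carried this program to a manifold $M$ with boundary. His quantum construction uses the method of images, and it makes three assumptions:

- the theory is topological normal to the boundary (a TNBFT);
- the theory and its boundary condition are amenable to doubling;
- there is a gauge fixing which is also amenable to doubling.

The first assumption excludes scalar fields and Yang–Mills theory. The second, as he points out, leaves out Chern–Simons theory with the chiral Wess–Zumino–Witten (WZW) boundary condition on a general three-manifold.

In this paper we drop all three. We ask only that the boundary condition be Lagrangian and that the linearized boundary value problem be elliptic. We call such a pair an *elliptic bulk-boundary system*.

### 1.1 Statement of Main Results

Let $\mathcal F$ be the sheaf of fields satisfying the boundary condition. Let $\mathcal O_{loc}$ be the complex of local functionals on $\mathcal F$, that is, of integrals over $M$ and $\partial M$ of Lagrangians with smooth coefficients. The following summarizes Theorems 3.5 and 4.4–4.7.

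**Theorem A.** *For every elliptic bulk-boundary system, on any manifold with boundary, the following hold.*

1. *The classical observables form a factorization algebra $\mathrm{Obs}^{cl}$, which has a quasi-isomorphic $P_0$ model.*
2. *The system has a regulator and can be renormalized to all orders with local counterterms. A quantization modulo $\hbar^g$ extends to one modulo $\hbar^{g+1}$ if and only if a class in $H^1(\mathcal O_{loc}(M))$ vanishes. The extensions then form a torsor for the degree $0$ cocycles of $\mathcal O_{loc}(M)$.*
3. *Every quantization has a factorization algebra $\mathrm{Obs}^q$ of observables, without $\hbar$-torsion, such that $\mathrm{Obs}^q/\hbar\cong\mathrm{Obs}^{cl}$.*
4. *A quantization for one regulator gives a quantization for any other, with quasi-isomorphic observables.*

The theorem applies to every TNBFT whose boundary condition is an elliptic complex, and so to every system amenable to doubling (Proposition 2.4). This ellipticity cannot be omitted (Remark 2.7). The theorem also applies to scalar fields and to Yang–Mills theory, with no product structure near the boundary.

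In Section 5 we show that the obstructions vanish in the example left out of [Rab21].

**Theorem B.** *Let $M$ be a compact oriented three-manifold with a complex structure on $\partial M$, and let $\mathfrak g$ be semisimple. Chern–Simons theory for $\mathfrak g$ with the chiral WZW boundary condition admits a quantization to all orders in $\hbar$. It therefore has a factorization algebra of quantum observables on $M$.*

### 1.2 A Sketch of the Methods

We replace the heat kernel by a *regulator*. This is a family $K_\epsilon$ of self-adjoint smoothing cochain maps on $\mathcal F$ which shrink to the diagonal and approach the identity faster than any power of $\epsilon$. Ellipticity gives a family with the right boundary behavior in one variable, and the Lagrangian condition corrects the other variable. Rapid convergence then allows us to symmetrize: if $A_\epsilon f$ decays rapidly and $A_\epsilon^t$ grows polynomially, then $A_\epsilon^tA_\epsilon f$ decays rapidly.

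Renormalization becomes a Poincaré lemma in $\epsilon$. We define a class of *tame* families of functionals on which $\partial_\epsilon$ is surjective, with kernel exactly $\mathcal O_{loc}$. The renormalization group equation is a triangular system in $\partial_\epsilon$, so no individual Feynman integral has to be estimated.

### 1.3 Comparison to Related Work

The closest work is [Rab21], which builds on [BY16, GRW20, Alb16]. Our obstruction theory and our definition of observables follow it and [Cos11, CG21]. We keep the renormalization group equation, the quantum master equation and the complex $\mathcal O_{loc}$. We replace the heat-kernel form of the locality axiom by tameness, and we do not compare the two axioms term by term when both apply.

Borji and Kopper [BK22, BK23] renormalize $\phi^4_4$ on a half-space, with power counting bounds that we do not attempt. For other treatments of boundaries in the BV formalism, see [CMR18, RS26]. Chern–Simons theory is quantized in holomorphic gauge in [GW19], and its boundary algebra on $\mathbb C\times\mathbb R_{\geq0}$ is computed in [GWB26]. For manifolds without boundary, see [CFG26].

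Several of our tools are borrowed. The flow equation is Polchinski's [Pol84]. Taylor subtraction along diagonals goes back to Epstein and Glaser [EG73]; see [DH19] for a version on manifolds. Polynomially growing and negligible families are the language of Colombeau [Col84], and one-sided mollifiers with vanishing moments appear in [Ryc99]. The parametrix in the appendix is of a standard kind [BdM71, ReS82, SS19].

We do not treat corners, or boundary conditions which are nonlocal or nonlinear.

### 1.4 Notations and Conventions

- Scalars are complex. Script letters denote sheaves of sections, a subscript $c$ denotes compact support, and $B^!=B^\vee\otimes\mathrm{Dens}$.
- We fix a collar $\partial M\times[0,1)$ with coordinate $t$. Charts meeting $\partial M$ have coordinates $(x',t)$ and frames independent of $t$. Distances refer to an auxiliary metric which is a product on the collar.
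- $\|\cdot\|_m$ is a $C^m$ norm over a compact set. Constants implicit in $\lesssim$ never depend on $\epsilon$.
- $\theta$ is a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
- $\mathcal F^{\hat\otimes k}$ consists of the smooth sections over $M^k$ satisfying the boundary condition in each variable.
- Commutators are graded.

### 1.5 Outline

Section 2 defines elliptic bulk-boundary systems. Section 3 constructs regulators. Section 4 treats counterterms, obstructions and observables. Section 5 proves Theorem B. The appendix supplies the input from elliptic theory.

## 2. Classical Bulk-Boundary Systems

In this section we define the systems under study, give examples, and introduce their classical observables.

### 2.1 Boundary conditions

Fix a graded vector bundle $E\to M$ of finite rank, with a fiberwise non-degenerate, graded skew, density-valued pairing of degree $-1$. Write $\langle\cdot,\cdot\rangle$ for its integral. Fix polydifferential operators $\ell_k$ making $\mathcal E[-1]$ a sheaf of $L_\infty$ algebras, and put $Q=\ell_1$. All data are smooth up to the boundary.

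Let $\mathcal N=C^\infty(\partial M,E)[[t]]$ be the complex of normal jets. A map between products of spaces of sections over $\partial M$ is *differential* if each component of the output is a differential operator applied to finitely many components of the input.

**Definition 2.1.** A **boundary condition** consists of a graded bundle $B\to\partial M$ and a degree $0$ differential map $\beta:\mathcal N\to\mathcal B$ which has a differential right inverse $\sigma$. We require that $\mathcal F=\{e\in\mathcal E:\beta e=0\}$ be closed under every $\ell_k$, and that the pairing on $\mathcal F_c$ be invariant for every $\ell_k$.

The operator $Q_B=\beta Q\sigma$ makes $\beta$ a cochain map. Let $\mathcal N_{\mathcal F}=\ker\beta\subset\mathcal N$. For $f\in\mathcal F_c$, Green's formula takes the form
$$\langle Qe,f\rangle+(-1)^{|e|}\langle e,Qf\rangle=\int_{\partial M}(\beta e,\gamma f),\tag{2.1}$$
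because the left side is a boundary integral which vanishes when $\beta e=0$. This defines a differential cochain map $\gamma:\mathcal N_{\mathcal F}\to\mathcal B^!$.

**Definition 2.2.** The boundary condition is **Lagrangian** if $\gamma$ is a homotopy equivalence, with differential inverse and homotopies.

Let $\mathcal G=\mathcal E\oplus\mathcal B[-1]$, with differential $Q_{\mathcal G}(e,b)=(Qe,\beta e-Q_Bb)$.

**Definition 2.3.** The system is **elliptic** if near each point of $M$ there are homogeneous frames of $E$ and $B$, and integer weights $w_a$ for their members, with the following properties. The entry of $Q_{\mathcal G}$ from $a$ to $b$ has order at most $w_b-w_a$, and the terms of exactly this order satisfy:

- **(E1)** the symbol of $Q$ is exact on $E_x$ for every covector $\xi\neq0$;
- **(E2)** for $x\in\partial M$ and $\xi'\neq0$, freezing coefficients and replacing $\partial_{x'}$ by $i\xi'$ gives an exact differential on $\mathscr S(\mathbb R_{\geq0},E_x)\oplus B_x[-1]$, where $\mathscr S$ denotes Schwartz functions.

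An **elliptic bulk-boundary system** is an elliptic system with a Lagrangian boundary condition.

These are the usual Douglis–Nirenberg and Shapiro–Lopatinskii conditions, stated for complexes.

We record two tools. Let $r$ be the normal order of $\beta$. We may take $\sigma$ polynomial in $t$. Then
$$\sigma_\epsilon=\theta(t/\epsilon)\sigma,\qquad \Pi_\epsilon=1-\sigma_\epsilon\beta$$
define a projection $\Pi_\epsilon:\mathcal E\to\mathcal F$.

Next, write $\beta e=\tilde\beta e|_{t=0}$ with $\tilde\beta$ a differential operator on the collar. Put $\pi_r=\sum_{j\le r}(-t)^j\partial_t^j/j!$, so that $\pi_ru=u|_{t=0}+O(t^{r+1})$. For a function $\chi$, the differential operator
$$\chi^\sharp=\chi-\theta(4t)\,\sigma\pi_r[\tilde\beta,\chi]$$
satisfies $\beta\chi^\sharp=\chi\beta$. It is linear in $\chi$ and supported in $\operatorname{supp}\chi$, and $1^\sharp=1$. Thus $\mathcal F$ has partitions of unity, and functionals on $\mathcal F$ have supports.

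### 2.2 Examples

Recall from [Rab21, §2.2] that a TNBFT has $\mathcal E=\mathcal E_\partial\hat\otimes\Omega^\bullet_{[0,1)}$ on the collar and is elliptic in the interior. Its boundary condition is a Lagrangian subbundle $L\subset E_\partial$ whose sections are closed under the brackets.

**Proposition 2.4.** *A TNBFT with $\mathcal L$ an elliptic complex is an elliptic bulk-boundary system. This includes every system amenable to doubling.*

*Proof.* Take $B=E_\partial/L\cong L^!$, and let $\beta$ be pullback to $\partial M$ followed by the quotient map. Then $\mathcal N_{\mathcal F}$ is the sum of $\mathcal L$ and the ideal generated by $t$ and $dt$. The ideal is contracted by $\int_0^t$, and $\gamma$ is the projection to $\mathcal L$. So the condition is Lagrangian.

Choose a complement $L'\cong L^!$. Let $w$ be weights for which $\mathcal L$ is elliptic. Give $L'$ and $B$ the weights $-w-c$, and give $dt$ weight $1$. For large $c$, the component $\mathcal L'\to\mathcal L$ of the differential has lower order. The symbol complex of $E_\partial$ is then the sum of that of $\mathcal L$ and its dual, so it is exact for $\xi'\neq0$. This gives (E2), and (E1) for $\xi'\neq0$. For $\xi'=0$, the factor $dt\wedge$ is exact.

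In a system amenable to doubling, $\mathcal L$ is an extension of two direct summands of an elliptic complex, joined by $\ell_{cross}$ [Rab21, §4.2]. Shifting the weights of one summand makes $\ell_{cross}$ of lower order. ∎

**Example 2.5 (Scalar fields).** Let $Q$ be the Laplacian of any metric, in degrees $0$ and $1$, with any potential as the interaction. Impose a Dirichlet, Neumann or Robin condition in degree $0$. These problems are elliptic. The map $\gamma$ records the complementary Cauchy datum. It is split surjective, and its kernel is contractible because the formal Cauchy problem is uniquely solvable. The fields lie in non-negative degrees, so $H^1(\mathcal O_{loc}(M))=0$.

**Example 2.6 (Yang–Mills theory).** For any metric, take a geodesic collar and the complex
$$\Omega^0\xrightarrow{d}\Omega^1\xrightarrow{d^*d}\Omega^1\xrightarrow{d^*}\Omega^0$$
tensored with $\mathfrak g$. It has fields $c,A,A^+,c^+$ in degrees $-1,0,1,2$, with weights $0,1,3,4$. Let $\beta$ be the pullback of $c$ and $A$. The boundary terms in the variation of the BV action involve these pullbacks, so Definition 2.1 holds. Condition (E1) is clear.

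For (E2), we check exactness on the kernel of $\beta$ for a tangential Fourier mode $\xi'\neq0$. Exactness at the two ends is immediate. If $d^*dA=0$, integration by parts gives $dA=0$, so $A=dc$ with $c(0)=0$. If $d^*A^+=0$, solve $(dd^*+d^*d)A=A^+$ with $A_{tan}(0)=0$ and $d^*A(0)=0$. Then $d^*A$ is harmonic and vanishes at $0$. Hence it vanishes, and $d^*dA=A^+$.

The map $\gamma$ records the normal components of $dA$ and $A^+$, and it is split surjective. Filter its kernel by the power of $t$ plus the weight. The leading differential consists of the isomorphisms $\partial_t:c\to A_t$, $\partial_t^2:A_{tan}\to A^+_{tan}$ and $\partial_t:A_t^+\to c^+$. The perturbation lemma gives a differential contraction.

*Remark 2.7.* The definition of a boundary condition in [Rab21] does not list ellipticity of $\mathcal L$, but some such assumption is needed. Consider abelian Chern–Simons theory on $T^2\times[0,1]$, with $L$ spanned by $dx$ and $dx\wedge dy$. The complex $\mathcal B$ has differential $\partial_y$, so its cohomology is infinite-dimensional, and hence so is that of $\mathcal F$. If an operator $K$ on $\mathcal F$ with smooth kernel were homotopic to the identity, then $1-K$ would be Fredholm on cocycles and would map them to coboundaries. This is impossible, so no regularized BV kernel exists.

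### 2.3 Local Action Functionals and Classical Observables

Let $\mathcal O^k_{loc}$ be the sheaf of symmetric $k$-linear functionals on $\mathcal F_c$ which are locally integrals over $M$ of smooth polydifferential densities. By Stokes's theorem, it contains such integrals over $\partial M$. It is a fine sheaf. Put $\mathcal O_{loc}=\prod_{k\geq1}\mathcal O^k_{loc}$.

The brackets $\ell_k$ with $k\geq2$ define a formal vector field $\ell$ on $\mathcal F$ and an interaction
$$I^{cl}(f)=\sum_{k\geq2}\frac1{(k+1)!}\langle f,\ell_k(f,\dots,f)\rangle .$$
The Chevalley–Eilenberg differential $d_{CE}$ is differentiation along $Q+\ell$. It makes $\mathcal O_{loc}$ a complex, namely the reduced complex of [Rab21, §2.3].

Let $\mathcal O^k(U)$ be the space of continuous symmetric $k$-linear functionals on $\mathcal F(U)$. These have compact support in $U^k$. The **classical observables** are
$$\mathrm{Obs}^{cl}(U)=\Big(\prod_{k\geq0}\mathcal O^k(U),\ d_{CE}\Big),$$
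with the usual product.

A **factorization algebra** is a prefactorization algebra satisfying codescent for Weiss covers. As in [CG21], our complexes carry complete filtrations and Čech complexes are completed accordingly. We describe only the underlying vector spaces.

**Lemma 2.8.** *The precosheaf $(\mathcal O^k,Q)$ satisfies Weiss codescent. Hence so does any precosheaf with a complete decreasing filtration whose successive quotients have this form.*

*Proof.* For a Weiss cover $\{U_i\}$ of $U$, the sets $U_i^k$ cover $U^k$. A cycle in the augmented Čech complex involves finitely many functionals, all supported in $Z^k$ for some compact $Z$. Choose a partition of unity $\{\chi_a\}$ so fine that each product $\prod_j\operatorname{supp}\chi_{a_j}$ meeting $Z^k$ lies in some $U_{i(\mathbf a)}^k$. Precompose the cycle with $\bigotimes_j\chi^\sharp_{a_j}$, adjoin the index $i(\mathbf a)$, sum over $\mathbf a$, and symmetrize. This gives a primitive for the Čech differential. The internal degrees are bounded, so the total complex is exact. The second claim follows by induction along the filtration and passage to the limit of surjective towers. ∎

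## 3. Regularized BV Kernels and Propagators

In this section we introduce the estimates which replace heat-kernel asymptotics, and we construct regulators.

### 3.1 Tame families

Let $U$ be a chart. A **family of type $(k,l)$**, with $k+l\geq1$, consists of continuous linear maps
$$T_\epsilon:\mathcal E_c(U)^{\hat\otimes k}\to\mathcal E(U)^{\hat\otimes l}$$
depending smoothly on $\epsilon\in(0,\epsilon_0]$. Type $(k,0)$ is a functional, and type $(0,l)$ is a smooth kernel.

For a real vector field $V$, let $\mathbf V$ be the sum of its actions in all the variables, and put $V\cdot T=\mathbf VT-T\mathbf V$. For a word $\mathbf w=V_1\cdots V_r$, possibly empty, write $\mathbf w\cdot T$ for the iterated commutator. Call $V$ *tangential* if it is pulled back from $\partial M$. In a chart which misses $\partial M$, every vector field counts as tangential.

**Definition 3.1.** The family $T$ is **tame** if the following hold for some $\delta\in(0,1)$.

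- **(T1)** On the support of the Schwartz kernel of $T_\epsilon$, all $k+l$ points are within $\epsilon^\delta$ of one another.
- **(T2)** For all $m,j$ there are $m',N$ such that, for every tangential word $\mathbf w$,
$$\|(\mathbf w\cdot\partial_\epsilon^jT_\epsilon)\varphi\|_m\lesssim\epsilon^{-N}\|\varphi\|_{m'}.$$
- **(T3)** The same estimate holds for every word when $\varphi$ is supported in $\{t>\epsilon^\delta\}^k$ and the left-hand norm is taken over $\{t>\epsilon^\delta\}^l$.

The implicit constant may depend on the word, but $m'$ and $N$ may not.

Decreasing $\delta$ weakens the conditions. A change of frame alters $\mathbf V$ by a multiplication operator, which does not affect them.

We identify families which agree near a point for small $\epsilon$, and we sheafify. Thus a tame family on $M$ is defined over each compact set for sufficiently small $\epsilon$, and all exponents are local. A tame family *on $\mathcal F$* is the restriction of a tame family to inputs in $\mathcal F$.

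**Lemma 3.2.** *Differential operators, local functionals and $\Pi_\epsilon$ are tame. Feeding one or more outputs of a tame family into inputs of another gives a tame family, provided that some input or output remains.*

*Proof.* Commutators with vector fields do not raise the order of a differential operator. For a local functional, we integrate by parts. No boundary term arises, since either the word is tangential or $\varphi$ vanishes near $\partial M$. The operator $\sigma_\epsilon\beta$ is differential along the boundary and kills sections supported in the interior. This proves the first claim.

For a composite, the bounds in (T1) add, and (T2) follows from the Leibniz rule. For (T3), decrease $\delta$. By (T1), the contracted variables then lie well inside the regions where (T3) holds for the two factors. Apply the Leibniz rule first, and then insert cutoffs to those regions. The cutoffs cost a power of $\epsilon$ which does not depend on the word. ∎

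**Lemma 3.3.** *Let $T$ be tame on $\mathcal F$, with $k\geq1$. Suppose that $T_\epsilon\varphi$ stays bounded as $\epsilon\to0$ for each $\varphi\in\mathcal F_c^{\hat\otimes k}$. Then $\int_0^\epsilon T_\eta\,d\eta$ is tame on $\mathcal F$.*

*Proof.* The family $T'=T\circ\Pi_{\epsilon_0}^{\otimes k}$ satisfies (T2) and (T3). Fix $m$. By the Banach–Steinhaus theorem, $\|T'_\epsilon\varphi\|_m\lesssim\|\varphi\|_{m'}$ for some $m'$, which we enlarge so that it also works in (T2) and (T3). We claim that those estimates hold, for $j=0$, with every $N>0$.

Suppose this is known for $\mathbf w$, and let $V$ be another letter. In (T3) we may assume that $V$ points strictly inward, since such fields span. Its forward flow then preserves $\{t>\epsilon^\delta\}$. For small $a\geq0$, put
$$u(a)=e^{a\mathbf V}(\mathbf w\cdot T')e^{-a\mathbf V}\varphi .$$
Then $\|u\|\lesssim\epsilon^{-\kappa}\|\varphi\|_{m'}$ for every $\kappa>0$, and $\|u^{(r)}\|\lesssim\epsilon^{-N}\|\varphi\|_{m'}$ for every $r$. The Landau–Kolmogorov inequality gives
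$$\|u'(0)\|_m\lesssim\epsilon^{-\kappa-N/r}\|\varphi\|_{m'}.$$
Since $u'(0)=(V\mathbf w\cdot T')\varphi$, the claim follows.

Taking $N=1/2$, we may integrate the estimates from $0$ to $\epsilon$. Composing the integral with $\Pi_\epsilon^{\otimes k}$ restores (T1). Its $\epsilon$-derivatives are controlled by those of $T$. ∎

### 3.2 Regulators

The pairing identifies kernels in $\mathcal F\hat\otimes\mathcal F$ with operators on $\mathcal F$. Symmetric kernels correspond to self-adjoint operators, and $Q^t=-Q$. Let $\mathcal K$ consist of the expressions $T+d\epsilon\,T'$, where $T$ and $T'$ are given by tame kernels in $\mathcal F\hat\otimes\mathcal F$. By Lemma 3.2, this is an algebra. It carries the differential
$$D=[Q,\cdot]+d\epsilon\,\partial_\epsilon ,$$
which commutes with taking adjoints.

A family of operators $T$ is **null** if, for every $f\in\mathcal F$, all derivatives of $T_\epsilon f$ in space and in $\epsilon$ are locally $O(\epsilon^\infty)$. Null families are preserved by $D$ and by left multiplication by tame families.

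**Definition 3.4.** A **regulator** is an element $\mathbf K=K_\epsilon-d\epsilon\,p_\epsilon\in\mathcal K$ of degree $0$ such that $D\mathbf K=0$, $\mathbf K^t=\mathbf K$, and $1-\mathbf K$ is null.

Thus $\partial_\epsilon K=-[Q,p]$. The **propagator** $P_\epsilon=\int_0^\epsilon p_\eta\,d\eta$ is self-adjoint and null, and it is tame by Lemma 3.3. It satisfies $DP=1-\mathbf K$.

**Theorem 3.5.** *Every elliptic bulk-boundary system has a regulator. The difference of two regulators is $DX$ for some self-adjoint null $X\in\mathcal K$.*

We say that $T$ has a *layered kernel* $(k,k_j)$ if, locally,
$$Tf(x)=\int_Mk(x,y)f(y)+\sum_{j\le j_0}\int_{\partial M}k_j(x,y')\,\partial_t^jf(y').$$
A family of smooth layered kernels is *negligible* if all its derivatives are $O(\epsilon^\infty)$. We need the following result, which is proved in the appendix.

**Proposition 3.6.** *There is a properly supported operator $H:\mathcal F\to\mathcal F$ of degree $-1$ such that $H_\infty=1-[Q,H]$ has a smooth layered kernel. In a chart, $H=A_++G$, where $A_+$ is the truncation of a pseudodifferential operator $A$. Moreover:*

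- **(H1)** *Off the diagonal, $A_+$ and $G$ have smooth layered kernels whose derivatives of order $r$ are $O(\varrho^{-N-r})$ for a fixed $N$. Here $\varrho=|x-y|$ for $A_+$, and $\varrho=|x'-y'|+t(x)+t(y)$ for $G$.*
- **(H2)** *For each $m$ there is an $m'$ with the following property. For every tangential word $\mathbf w$ and compactly supported $u$, the functional $f\mapsto\langle u,(\mathbf w\cdot H)f\rangle$ is local, and its coefficients have $C^m$ norm $\lesssim\|u\|_{m'}$. The same bound holds for $(\mathbf w\cdot A)^tu$, for every word, when $u$ is supported in the interior.*

*Proof of Theorem 3.5.*

**Step 1: a mollifier.** By [Dur89], every sequence is the moment sequence of a Schwartz function supported on a half-line. Taking products, choose a Schwartz function $\psi$ on $\mathbb R^n$, supported in $\{z_n\geq0\}$, with integral $1$ and all other moments $0$. For a partition of unity $\{\chi_a\}$ subordinate to charts, put
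$$J_0f(x)=\sum_a\chi_a(x)\int\psi(z)\,\theta(\epsilon|z|)\,f(x+\epsilon^2z)\,dz .$$
The kernel of $J_0$ vanishes to infinite order for $y\in\partial M$. It is tame. Indeed, in the variables $x$ and $z=(y-x)/\epsilon^2$, the operator $\mathbf V$ is $V(x)\cdot\partial_x$ plus a field of size $O(|z|)$ in the $z$ direction, and the latter preserves Schwartz bounds.

Expand $f$ in a Taylor series at $x$. The moments of $\psi\,\theta(\epsilon|z|)$ differ from those of $\psi$ by $O(\epsilon^\infty)$. Hence, for all large $r$,
$$|\partial_x^\alpha\partial_\epsilon^j(f-J_0f)(x)|\lesssim\epsilon^{r-N}\|f\|_{C^r(B(x,c\epsilon))},\qquad N=N(\alpha,j).\tag{3.1}$$
So $J=\Pi_\epsilon J_0$ lies in $\mathcal K$, and $1-J=\Pi_\epsilon(1-J_0)$ is null on $\mathcal F$.

**Step 2: a closed family.** Define $\widetilde{\mathcal K}$ like $\mathcal K$, using operators on $\mathcal F$ with layered kernels. We require that $k$ be tame and that the $k_j$ satisfy (T1) and (T2).

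By (3.1) and (H1), where $d(x,y)\geq\epsilon^{1/2}$, each derivative of the layered kernel of $(1-J_0)H$ is $O(\epsilon^{r/2-N})$ for all $r$. So the kernel is negligible there. Multiply the Schwartz kernel of $(1-J_0)H$ by $\theta(d(x,y)^2/\epsilon)$, and compose on the left with $\Pi_\epsilon$. The result $Y:\mathcal F\to\mathcal F$ is null, satisfies (T1), and differs from $(1-J)H$ by a negligible kernel.

Put $S=1-DY$. Then $DS=0$, the family $1-S$ is null, and $S$ satisfies (T1). Modulo negligible kernels,
$$S=J+(1-J)H_\infty+(DJ)H .$$
The middle term is negligible by (3.1). The layered kernel of the last term satisfies (T2), by the Leibniz rule and (H2).

Where $t(x)>\epsilon^{1/2}$, we have $DJ=-D(1-J_0)$. There $(DJ)G$ is negligible by (3.1) and (H1), and $(DJ)A_+$ satisfies (T3) by the last part of (H2). Therefore $S\in\widetilde{\mathcal K}$.

**Step 3: the second variable.** A linear local functional on $\mathcal F$ can be written uniquely as $\langle e,\cdot\rangle+\mu$, with $e\in\mathcal E$ and $\mu$ a boundary integral normalized by $\mu\sigma=0$. Send it to $(\beta e,\mu)$. The kernel of this map is $\mathcal F$. By (2.1), it is a cochain map onto the cone of the transpose of $\gamma$. Since the boundary condition is Lagrangian, this cone has a differential contracting homotopy $h$.

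Apply this construction in the second variable of $T\in\widetilde{\mathcal K}$. We obtain a section $[T]$ over $M\times\partial M$ which satisfies (T1), (T2), and the boundary condition in the first variable. It vanishes exactly when $T\in\mathcal K$. Every such section occurs, since we can lift $(b,\mu)$ to $(\sigma_\epsilon b,\mu)$.

Choose $Z\in\widetilde{\mathcal K}$ with $[Z]=h[S]$. Since $S$ is closed, $S-DZ\in\mathcal K$. Also $ZJ\in\mathcal K$, by Lemma 3.2. Hence
$$\mathbf K'=S-D\big(Z(1-J)\big)$$
is a closed element of $\mathcal K$, and $1-\mathbf K'=D\big(Y+Z(1-J)\big)$ is null.

**Step 4: symmetry.** Define $\mathbf K$ by
$$1-\mathbf K=(1-\mathbf K')^t(1-\mathbf K').$$
Then $\mathbf K$ lies in $\mathcal K$ and is closed and self-adjoint. The right-hand side is a tame family times a null one, so it is null. Thus $\mathbf K$ is a regulator.

Finally, let $\mathbf K^0,\mathbf K^1$ be regulators with propagators $P^0,P^1$. Put $X'=P^0\mathbf K^1-\mathbf K^0P^1$. By Lemma 3.2, $P^i\mathbf K^j$ and its adjoint $\mathbf K^jP^i$ lie in $\mathcal K$. Both are null, the first because $P^i\mathbf K^j=P^i-P^i(1-\mathbf K^j)$. We have
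$$DX'=(1-\mathbf K^0)\mathbf K^1-\mathbf K^0(1-\mathbf K^1)=\mathbf K^1-\mathbf K^0 .$$
Take $X=\frac12(X'+X'^t)$. ∎

## 4. Interacting Quantum Bulk-Boundary Systems

In this section we prove the remaining parts of Theorem A.

### 4.1 Counterterms and Renormalization

Let $\mathcal T^k$ be the sheaf of symmetric tame families of type $(k,0)$ on $\mathcal F$.

**Proposition 4.1.** *For $k\geq1$, the sequence*
$$0\to\mathcal O^k_{loc}(M)\to\mathcal T^k(M)\xrightarrow{\ \partial_\epsilon\ }\mathcal T^k(M)\to0$$
*is exact.*

*Proof.* Since $\mathcal O^k_{loc}$ is fine, it suffices to work locally. We treat a boundary chart, since an interior chart needs only part of the argument. Let $T$ be tame on $\mathcal E$. We may cut it off to have compact support, and we may symmetrize at the end. In this proof, (T2) and (T3) refer to the case $j=0$.

We use two coordinate systems $(x,z)$ on $U^k$:

- for the *bulk diagonal*, $x=x_1$ and $z=(x_a-x_1)_{a\geq2}$;
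- for the *boundary diagonal*, $x=x_1'$ and $z=\big((x_a'-x_1')_{a\geq2},t_1,\dots,t_k\big)$.

In either system, let $\tau_q\varphi$ be the Taylor polynomial of $\varphi$ in $z$ of degree less than $q$. Define the *moments* of $T$ by $c_\nu(u)=T(u(x)z^\nu/\nu!)$. Then
$$T\tau_q\varphi=\sum_{|\nu|<q}c_\nu\big(\partial_z^\nu\varphi(\cdot,0)\big).$$
We make two observations.

*(i) Moments are smooth.* The derivatives of $c_\nu$ are, up to sign, moments of $\mathbf w\cdot T$ for words in coordinate fields. By (T2) and Sobolev embedding, the boundary moments are smooth, with all derivatives $O(\epsilon^{-N})$. By (T1), (T3) and Sobolev embedding on balls of radius $\epsilon^\delta$, the bulk moments are smooth on $\{t\geq4\epsilon^\delta\}$. There all their derivatives are $O(\epsilon^{-N'})$, with $N'$ independent of the number of derivatives.

*(ii) Remainders are bounded.* Suppose that $T$ is supported within $O(\epsilon^\delta)$ of $\{z=0\}$ and satisfies (T2). Then for large $q$, the family $T(1-\tau_q)$ satisfies (T2) with $N=0$.

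To see this, write $\mathbf V=V(x)\cdot\partial_x+V'(x,z)\cdot\partial_z$, where $V'(x,0)=0$. This operator preserves the sections vanishing to order $q$ at $z=0$. The commutator with it preserves the class of operators
$$\varphi\mapsto\sum_{|\nu|<q}a_\nu(x,z)\,\partial_z^\nu\varphi(x,0).$$
By the Leibniz rule, $\big(\mathbf w\cdot(T(1-\tau_q))\big)\varphi$ is therefore a sum of terms $(\mathbf w'\cdot T)\phi$, where $\phi$ vanishes to order $q$ and $\|\phi\|_q\lesssim\|\varphi\|_{2q}$. Cutting $\phi$ off at $|z|\sim\epsilon^\delta$ bounds each term by $\epsilon^{\delta(q-m')-N}\|\varphi\|_{2q}$. For the bulk diagonal, the same argument gives (T3) with $N=0$ on $\{t>8\epsilon^\delta\}$.

*Surjectivity.* Seeley's operator [See64] extends functions from a half-space and is bounded in every $C^m$ norm. Use it to extend the bulk moments with $|\nu|<q$ from $\{t\geq4\epsilon^\delta\}$ to $\{t\geq0\}$. They become the coefficients of a local functional $C'_\epsilon$, and all their derivatives are $O(\epsilon^{-N'})$.

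Put $\vartheta=1-\theta(t_1/4\epsilon^\delta)$. Then
$$\vartheta(T-C')=\vartheta T(1-\tau_q).$$
For large $q$, this satisfies (T2) with $N=0$, by (ii) applied to $\vartheta T$.

The remaining part $T''=(1-\vartheta)(T-C')$ satisfies (T2) and is supported within $O(\epsilon^\delta)$ of the boundary diagonal. Let $C''=T''\tau_{q'}$, using the boundary coordinates. By (i), this is a local functional on $\partial M$. By (ii), $T''-C''$ satisfies (T2) with $N=0$ for large $q'$.

The *counterterm* is $C=C'+C''$. We have shown that $T-C$ satisfies (T2) with $N=0$. On sections supported in $\{t>8\epsilon^\delta\}^k$ it equals $T(1-\tau_q)$, so it also satisfies (T3) with $N=0$ there. These regions grow as $\epsilon$ decreases, while the supports shrink. Hence
$$\int_0^\epsilon(T_\eta-C_\eta)\,d\eta-\int_\epsilon^{\epsilon_0}C_\eta\,d\eta$$
satisfies (T1)–(T3), with a smaller $\delta$. Its derivative is $T_\epsilon$, so it is tame.

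*The kernel.* Local functionals are tame by Lemma 3.2. Conversely, suppose that $T_\epsilon$ restricts to a constant $X$ on $\mathcal F$. By (T1), $X$ is supported on the diagonal. A distribution of finite order supported on $\{z=0\}$ equals its composite with $\tau_q$ for large $q$ [Hör90, Theorem 2.3.5].

In the interior, the bulk moments of $X$ do not depend on $\epsilon$. Taking $4\epsilon^\delta=t$ in (i) gives
$$|\partial^\alpha c_\nu|\lesssim t^{-N'/\delta}\qquad\text{for every }\alpha .$$
The exponent does not depend on $\alpha$. Repeated integration in $t$ therefore shows that every derivative of $c_\nu$ is bounded. So $c_\nu$ is smooth up to the boundary.

Subtract the local functional with these coefficients. The remainder $X'$ is supported on the boundary diagonal, and so is $X'\circ\Pi_{\epsilon_0}^{\otimes k}$. The latter satisfies (T2), so its boundary moments are smooth by (i). Hence $X'$ is local. ∎

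### 4.2 Definition of Quantum Bulk-Boundary Systems

Fix a regulator. Let $\Delta$ and $\Gamma$ be the second-order operators on functionals given by contraction with the kernels of $K_\epsilon$ and $p_\epsilon$. Let $\{\cdot,\cdot\}$ and $\{\cdot,\cdot\}_\Gamma$ be the associated brackets. We fix their signs so that $\{I^{cl},\cdot\}$ is differentiation along $K_\epsilon\ell$ and $\partial_\epsilon\Delta=[\Gamma,Q]$. Then
$$(Q+\hbar\Delta)^2=0,\qquad[\partial_\epsilon-\hbar\Gamma,\ Q+\hbar\Delta]=0.\tag{4.1}$$
By Lemma 3.2, these operators and brackets preserve tame functionals. As usual, interactions are taken modulo constants.

**Definition 4.2.** A **pre-theory** is a degree $0$ series $I=\sum\hbar^gI_{g,k}$, with $I_{g,k}\in\mathcal T^k(M)$, $k\geq1$ and $2g+k\geq3$. It must satisfy the renormalization group equation
$$\partial_\epsilon I=\tfrac12\{I,I\}_\Gamma+\hbar\Gamma I,\tag{4.2}$$
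and its $\hbar^0$ part $I_0$ must tend to $I^{cl}$ on each field as $\epsilon\to0$.

A **quantization** is a pre-theory which also satisfies the quantum master equation
$$\mathcal R:=QI+\tfrac12\{I,I\}+\hbar\Delta I=0 .$$

Equation (4.2) is the infinitesimal form of Costello's equation $I_\eta=W(P_\eta-P_\epsilon,I_\epsilon)$. We write $I_g$ for the coefficient of $\hbar^g$, and put
$$\widehat Q=Q+\{I,\cdot\}+\hbar\Delta,\qquad\nabla=\partial_\epsilon-\{I,\cdot\}_\Gamma-\hbar\Gamma .$$
Conjugating (4.1) by $e^{I/\hbar}$ gives the standard identities [Cos11, Chapter 5]. For a pre-theory,
$$\nabla\mathcal R=0,\qquad\widehat Q\mathcal R=0.\tag{4.3}$$
If $\mathcal R=0$, then $\widehat Q^2=0$ and $[\nabla,\widehat Q]=0$. These statements also hold modulo any power of $\hbar$.

### 4.3 Obstruction Theory

Call a functional *Hamiltonian* if its derivative at $f$ is $\langle v(f),\cdot\rangle$, where the Taylor components of $v$ are continuous multilinear maps into $\mathcal F$. If $I$ is Hamiltonian with vector field $v$, then $\{I,\cdot\}$ is differentiation along $K_\epsilon v$, and $\{I,\cdot\}_\Gamma$ is differentiation along $\pm p_\epsilon v$.

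**Lemma 4.3.** *There is exactly one pre-theory $I_0$ modulo $\hbar$, and it is a quantization modulo $\hbar$. The map $X\mapsto\lim_{\epsilon\to0}X_\epsilon$ is an isomorphism from the tame solutions of*
$$\partial_\epsilon X=\{I_0,X\}_\Gamma\tag{4.4}$$
*onto $\mathcal O_{loc}(M)$. It carries $Q+\{I_0,\cdot\}$ to $d_{CE}$.*

*Proof.* All limits below are pointwise. They can be composed, by the Banach–Steinhaus theorem.

The components of $I_0$ are forced by the recursion
$$I_{0,k}=I_k^{cl}+\int_0^\epsilon\tfrac12\big(\{I_0,I_0\}_\Gamma\big)_k\,d\eta ,$$
whose integrand involves only lower components. Suppose that these are tame and Hamiltonian, with vector field $v_\epsilon\to\ell$. The integrand is tame. Since $p_\epsilon$ is self-adjoint and the Hessian of $I_0$ is symmetric, the integrand is Hamiltonian with vector field $\pm dv_\epsilon(p_\epsilon v_\epsilon)$. This tends to zero because $p$ is null. So the integral exists and is Hamiltonian, and it is tame by Lemma 3.3. This completes the induction.

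Equation (4.4) is triangular in the same way. Integrating from $0$, every local functional is the limit of a unique solution, which is tame by Lemma 3.3. Conversely, the lowest component of a tame solution is constant in $\epsilon$, so it is local by Proposition 4.1. Subtract the corresponding solution and continue. This gives the bijection.

By (4.3), the $\hbar^0$ part of $\mathcal R$ solves (4.4). Since $K_\epsilon v_\epsilon\to\ell$, its limit is the Hamiltonian of $\pm\frac12[Q+\ell,Q+\ell]=0$. So it vanishes. Hence $Q+\{I_0,\cdot\}$ preserves the solutions of (4.4), and it tends to $d_{CE}$. ∎

**Theorem 4.4.** *Let $g\geq1$. Every pre-theory modulo $\hbar^g$ extends to one modulo $\hbar^{g+1}$. The extensions form a torsor for the degree $0$ part of $\mathcal O_{loc}(M)$.*

*A quantization modulo $\hbar^g$ determines a class in $H^1(\mathcal O_{loc}(M))$, which vanishes if and only if the quantization extends. In that case, the extensions form a torsor for the degree $0$ cocycles.*

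*Proof.* The coefficient of $\hbar^g$ in (4.2) reads
$$\partial_\epsilon I_g=\{I_0,I_g\}_\Gamma+(\text{tame terms in }I_0,\dots,I_{g-1}).$$
Solve it by induction on the number of fields, using Proposition 4.1. Two solutions differ by a solution of (4.4), that is, by a local functional.

If we started from a quantization, then $\mathcal R=\hbar^g\mathcal R_g$ modulo $\hbar^{g+1}$. By (4.3) and Lemma 4.3, $\mathcal R_g$ corresponds to a cocycle of degree $1$ in $\mathcal O_{loc}(M)$. Changing $I_g$ by the local functional $X$ changes this cocycle by $d_{CE}X$. ∎

### 4.4 The Factorization Algebras of Observables

Fix a quantization. An **observable on $U$** is a series $O=\sum_{g,k\geq0}\hbar^gO_{g,k}$ satisfying $\nabla O=0$. Each $O_{g,k}$ is the germ at $\epsilon=0$ of a smooth family in $\mathcal O^k(U)$, supported in a compact subset of $U^k$ which does not depend on $\epsilon$.

By (T1), $\nabla$ and $\widehat Q$ preserve this support condition, once $\epsilon$ is small enough for the component in question. Let $\mathrm{Obs}^q(U)$ be the complex of observables, with differential $\widehat Q$.

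**Theorem 4.5.** *Multiplication of germs makes $\mathrm{Obs}^q$ a factorization algebra. It has no $\hbar$-torsion, and $\mathrm{Obs}^q/\hbar\cong\mathrm{Obs}^{cl}$ as factorization algebras.*

*Proof.* Let $O$ and $O'$ be observables on disjoint open sets. The supports of any two of their components are a positive distance apart. By (T1), each component of $\{O,O'\}$ and $\{O,O'\}_\Gamma$ vanishes for small $\epsilon$. Hence $OO'$ is an observable, and $\widehat Q$ obeys the Leibniz rule on it. Associativity and symmetry are those of the product of functionals. So $\mathrm{Obs}^q$ is a prefactorization algebra.

Order the pairs $(g,k)$ lexicographically by $(2g+k,g)$. Each pair has finitely many predecessors. The operator $\hbar\Gamma$ preserves $2g+k$ and raises $g$, while $\{I,\cdot\}_\Gamma$ raises $2g+k$. So $\nabla O=0$ expresses $\partial_\epsilon O_{g,k}$ in terms of earlier components.

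Any partial solution extends by one more component. Indeed, for small $\epsilon_0$, the right-hand side is supported in one compact subset of $U^k$ for all $\epsilon\le\epsilon_0$, and we integrate from $\epsilon_0$. The constant of integration is an arbitrary element of $\mathcal O^k(U)$.

Filter $\mathrm{Obs}^q(U)$ by the first non-zero component. The filtration is complete, and its successive quotients are the spaces $\hbar^g\mathcal O^k(U)$. The induced differential is $Q$, because $\hbar\Delta$ and $\{I,\cdot\}$ move components later. The induced products are the classical ones. Lemma 2.8 now gives codescent.

Multiplication by $\hbar$ is injective, and its image consists of the observables whose $g=0$ part vanishes. The equations for $g=0$ involve only $g=0$, and the extension argument lifts each of their solutions. Thus $\mathrm{Obs}^q(U)/\hbar$ is the space of compactly supported solutions of (4.4), with constants included.

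As in Lemma 4.3, integration from $0$ shows that $O\mapsto\lim_{\epsilon\to0}O_\epsilon$ identifies this space with $\mathrm{Obs}^{cl}(U)$. The limit respects products and differentials. ∎

**Theorem 4.6.** *$\mathrm{Obs}^{cl}$ is a factorization algebra. The Hamiltonian observables form a quasi-isomorphic sub-factorization algebra with a Poisson bracket of degree $+1$.*

*Proof.* The first claim follows from Lemma 2.8. The bracket of two Hamiltonian observables is the derivative of one along the vector field of the other. Its vector field is their commutator. Invariance of the pairing on $\mathcal F$ shows that $d_{CE}$ preserves Hamiltonian observables and is a derivation of the bracket, exactly as in [Rab21, §2.4].

For the quasi-isomorphism, filter by the number of fields. Let $O\in\mathcal O^k(U)$ be such that $QO$ is Hamiltonian. For small $\epsilon$, the observable $O\circ K_\epsilon^{\otimes k}$ is supported in $U^k$ and is Hamiltonian. The symmetrization of
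$$\sum_aK_\epsilon^{\otimes(a-1)}\otimes P_\epsilon\otimes1^{\otimes(k-a)}$$
is a homotopy between $1$ and $K_\epsilon^{\otimes k}$. It preserves Hamiltonian observables, because $K_\epsilon$ and $P_\epsilon$ are self-adjoint operators on $\mathcal F$. So $O$ is exact modulo Hamiltonian observables, and the quotient complex is acyclic. ∎

**Theorem 4.7.** *Let $\mathbf K^0,\mathbf K^1$ be regulators, and let $I^0$ be a quantization for $\mathbf K^0$. There is a quantization $I^1$ for $\mathbf K^1$ whose observables are joined to those of $I^0$ by a zigzag of quasi-isomorphisms.*

*Proof.* Let $\Omega=\mathbb C[s,ds]$, with de Rham differential $d_s$. With $X$ as in Theorem 3.5,
$$\mathbf K^0+(D+d_s)(sX)$$
is a regulator over $\Omega$ which restricts to $\mathbf K^s$ at $s=0,1$. Sections 4.2–4.4 apply over $\Omega$, with $Q+d_s$ in place of $Q$ and with each component polynomial in $s$.

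We extend $I^0$ over $\Omega$ by induction on $g$. At each order, adjust the pre-theory by a local functional so that it restricts to $I^0$ at $s=0$. The obstruction cocycle then lies in the kernel of evaluation at $s=0$. This kernel is acyclic, so we can remove the obstruction without changing the restriction.

Let $I^1$ be the value at $s=1$. The two evaluation maps on observables are quasi-isomorphisms on the successive quotients $\mathcal O^k(U)\otimes\Omega$, and hence are quasi-isomorphisms. ∎

## 5. Chern–Simons Theory on a Three-Manifold: An Example

In this section we prove Theorem B. The fields are $\Omega^\bullet_M\otimes\mathfrak g[1]$, and the boundary condition is $\mathcal L=\Omega^{1,\bullet}_{\partial M}\otimes\mathfrak g$. The complex $\mathcal L$ is elliptic, so Proposition 2.4 applies. We first show that the boundary contributes no obstruction. We then remove the bulk obstruction by a symmetry.

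Let $\mathcal O^\partial\subset\mathcal O_{loc}$ be the subcomplex of integrals over $\partial M$. The quotient $\mathcal O^{bulk}$ consists of Lagrangians on $M$ modulo total derivatives, and it does not depend on the boundary condition.

**Proposition 5.1.** *For any elliptic bulk-boundary system with $B$ concentrated in degrees $\le0$, the map $H^1(\mathcal O_{loc}(M))\to H^1(\mathcal O^{bulk}(M))$ is an isomorphism.*

*Proof.* Filter $\mathcal O^\partial$ by the number of fields. The successive quotients are the $k$-linear local functionals on $\mathcal N_{\mathcal F}$, with differential $Q$. By Definition 2.2, they are homotopy equivalent to the $k$-linear local functionals on $\mathcal B^!$. The bundle $B^!$ lies in degrees $\geq0$, so these functionals lie in degrees $\le0$. By completeness, $H^i(\mathcal O^\partial(M))=0$ for $i>0$. The sheaves are fine, so the long exact sequence gives the claim. ∎

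The proposition applies to Example 2.6. It also applies to the present system, where $\mathcal B=\Omega^{0,\bullet}_{\partial M}\otimes\mathfrak g[1]$.

For open $W\subset M$, the de Rham description of local functionals ([Cos11, Chapter 5, §6] and [Rab21, §2.3]) and the formal Poincaré lemma give
$$\mathcal O^{bulk}(W)\simeq\Omega^\bullet(W)\otimes C^\bullet_{red}(\mathfrak g)[3].$$
This is natural for orientation-preserving open embeddings. For semisimple $\mathfrak g$ we have $H^1(\mathfrak g)=H^2(\mathfrak g)=H^4(\mathfrak g)=0$. Therefore
$$H^i(\mathcal O^{bulk}(W))\cong H^i(W)\otimes H^3(\mathfrak g),\qquad i=0,1.\tag{5.1}$$

*Proof of Theorem B.* Choose a finite union $\Lambda$ of disjoint embedded circles in the interior of $M$ which span $H_1(M;\mathbb C)$. A tubular neighborhood $W$ of $\Lambda$ is a union of solid tori. On each of them, let
$$\iota(\phi,x,y)=(-\phi,x,-y).$$
This involution preserves the orientation, so it is a symmetry of the classical theory on $W$. By (5.1) and Proposition 5.1, we have the following facts:

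- the restriction $H^1(\mathcal O_{loc}(M))\to H^1(\mathcal O_{loc}(W))$ is injective;
- $\iota$ acts by $-1$ on $H^1(\mathcal O_{loc}(W))$;
- $\iota$ acts by $+1$ on $H^0(\mathcal O_{loc}(W))$.

We shrink $W$ at each stage below. The letter $\chi$ denotes a cutoff supported in $W$ and equal to $1$ near $\Lambda$. It acts on local functionals by multiplying the fields.

Choose a regulator $\mathbf K$. By Theorem 3.5, $\iota\mathbf K-\mathbf K=DX$ on $W$, with $X$ self-adjoint and null. Then $\mathbf K+\frac12D(\chi X\chi)$ is a regulator on $M$ which is invariant near $\Lambda$. We use this regulator. By uniqueness, $I_0$ is invariant near $\Lambda$.

Suppose that we have a quantization modulo $\hbar^g$ which is invariant on $W$. Extend it to a pre-theory by some $I_g$. On $W$, the difference $\iota I_g-I_g$ solves (4.4), so it corresponds to a local functional $X$. Changing $I_g$ by $\frac12\chi X$ makes it invariant near $\Lambda$.

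The obstruction cocycle $\mathcal R_g$ is now invariant near $\Lambda$. Its class there is equal to its own negative, and so it vanishes. By injectivity, $\mathcal R_g=d_{CE}Y$ on all of $M$.

On $W$, the functional $Y-\iota Y$ is a closed, anti-invariant element of degree $0$. Since $\iota$ acts trivially on $H^0$, it equals $d_{CE}Z$ for some $Z$. Then
$$Y'=Y-\tfrac12d_{CE}(\chi Z)$$
is invariant near $\Lambda$, and $d_{CE}Y'=\mathcal R_g$. Changing $I_g$ by $-Y'$ gives a quantization modulo $\hbar^{g+1}$ which is invariant near $\Lambda$.

This completes the induction. Theorem 4.5 supplies the factorization algebra. ∎

## Appendix. Elliptic Boundary Value Problems

Here we prove Proposition 3.6. We use Boutet de Monvel's calculus [BdM71, ReS82, Gru96]; a summary appears in [SS19, §3.1]. Its operators are matrices of truncated pseudodifferential operators with the transmission property, singular Green operators, Poisson operators, trace operators, and pseudodifferential operators on $\partial M$. Each has an order $\mu$ and a class $d\geq0$. We need the following standard facts.

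- **(B1)** An operator of order and class $(\mu_0,d_0)$, followed by one with $(\mu_1,d_1)$, has order $\mu_0+\mu_1$ and class $\max(d_0,d_1+\mu_0)$. Asymptotic sums of bounded class exist. The operators are pseudolocal, and those of order $-\infty$ have smooth layered kernels.
- **(B2)** The interior and boundary principal symbols are multiplicative, and every compatible pair occurs. When both vanish, the order drops by one.
- **(B3)** The operators are bounded between Sobolev spaces of large index, with a loss depending only on the order. A singular Green operator of class $d$ has the form $G_0+\sum_{j<d}K_j\,\partial_t^j|_{t=0}$, with $G_0$ of class $0$ and $K_j$ Poisson. The adjoints of $G_0$ and $K_j$ belong to the calculus, as does that of $A_+$ when $A$ has order $\le0$.

*Proof of Proposition 3.6.* We first construct a parametrix for $\mathcal G$ near a point, measuring orders with the weights of Definition 2.3.

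*The interior symbol.* By (E1), the symbol of $Q$ has a smooth contracting homotopy $\mathsf p$ on the cosphere bundle. Contracting homotopies form an affine space. Averaging over $\xi\mapsto-\xi$ and extending, we may assume
$$\mathsf p_{ba}(x,\lambda\xi)=\lambda^{w_b-w_a}\mathsf p_{ba}(x,\xi)$$
for all real $\lambda\neq0$. This implies the transmission property.

*The boundary symbol.* Let $\mathsf q$ be the boundary symbol of $Q_{\mathcal G}$, and let $\mathsf p_+$ be the truncated Fourier multiplier in the normal direction. The cochain map $\mathsf g=1-[\mathsf q,\mathsf p_+]$ has finite rank. Indeed, it comes from the boundary terms produced by integrating $\partial_t$ by parts, and from maps into $B_x$. So $\mathsf g=\mathsf u\mathsf v$, where $\mathsf u$ and $\mathsf v$ are smooth families built from Poisson symbols, trace symbols and matrices, and the product factors through a finite-dimensional space.

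Fix a point $\xi_0$ of the cosphere bundle of $\partial M$. By (E2), the boundary symbol complex at $\xi_0$ has a linear contraction $\mathsf c$. Put $\mathsf p'=\mathsf p_++\mathsf c\,\mathsf u(\xi_0)\,\mathsf v$. Then
$$[\mathsf q,\mathsf p']=1-\mathsf u'\mathsf v',$$
with $\mathsf u',\mathsf v'$ of the same kind and $\mathsf u'\mathsf v'=0$ at $\xi_0$. Near $\xi_0$, this cochain map has the inverse $1+\mathsf u'(1-\mathsf v'\mathsf u')^{-1}\mathsf v'$. Multiplying $\mathsf p'$ by the inverse gives a contracting homotopy compatible with $\mathsf p$. We patch these homotopies by a partition of unity and extend by homogeneity.

*The local parametrix.* By (B2), there is an operator $\mathcal H_0$ with $[Q_{\mathcal G},\mathcal H_0]=1-\mathcal Y$, where $\mathcal Y$ has weighted order $-1$. It commutes with $Q_{\mathcal G}$. By (B1), its powers have bounded class. So the asymptotic sum $\mathcal H_0\sum_j\mathcal Y^j$ is a local parametrix.

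*Gluing.* The operators on $\mathcal G$, modulo those of order $-\infty$, form a bounded complex of fine sheaves of algebras. We have shown that $1$ is locally a coboundary, so this complex is exact. Its global sections are therefore exact too. This gives a properly supported global parametrix $\mathcal H$, of locally finite order and class.

*Passing to $\mathcal F$.* There is a properly supported Poisson operator which extends a boundary section $b$ as $b+O(t^\infty)$; locally its symbol is $\theta(t|\xi'|)$ for large $\xi'$. Combining it with $\sigma$ gives a Poisson operator $\hat\sigma$ with $\beta\hat\sigma=1$. The map
$$r(e,b)=e-\hat\sigma\beta e-(Q\hat\sigma-\hat\sigma Q_B)b$$
is a cochain retraction of $\mathcal G$ onto $\mathcal F$. Put $He=r\mathcal H(e,0)$. Then $H=A_++G$ with $G$ singular Green, and $1-[Q,H]$ agrees on $\mathcal F$ with an operator of order $-\infty$.

*The estimates.* Multiplying the kernel of $A$ by a component of $x-y$ lowers its order by one. The same holds for the kernels of $G_0$ and $K_j$, with the factors $x'-y'$, $t(x)$ and $t(y)$. A derivative raises the order by one, and kernels of sufficiently negative order are bounded. This proves (H1).

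For (H2), commutators with tangential vector fields preserve order and class. Commutators of $A$ with arbitrary vector fields preserve order. It thus suffices to bound the transpose of an operator in terms of its order and class. Write $A=A'\Theta$ modulo smoothing operators, with $\Theta$ an elliptic differential operator and $A'$ of order $\le0$. Then $A_+-A'_+\Theta$ is singular Green. Apply (B3) to each term and integrate $\Theta$ by parts. ∎
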